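\documentclass{amsart}

\usepackage{enumerate,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dom}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[P\'olya's Conjecture and Rotational Symmetry]
{P\'olya's Conjecture on Domains with Rotational Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 Mathematics Subject Classification. 35P15, 58J50.}

\begin{abstract}
P\'olya conjectured that the Dirichlet counting function of a Euclidean domain never exceeds its Weyl term. We prove this for every open set of finite measure that is invariant under the rotations of a four-dimensional subspace. This covers all domains of revolution in dimension at least five, with no assumption on shape, topology or boundary. We also prove the conjecture for complete Hartogs domains in every dimension, and for the domains of revolution in $\R^3$ that are convex in the direction of the axis, among them the solid tori. The proofs use a first-order system that resembles the one in Vertman's construction of refined analytic torsion.
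\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$ be an open set of finite measure with Dirichlet eigenvalues $0<\lambda_1\le\lambda_2\le\dots$, and let $\omega_d$ be the volume of the unit ball. P\'olya's conjecture, first stated in [P1] for the plane, says that Weyl's asymptotic value is a lower bound for each eigenvalue:
\begin{align}\label{polya}
\lambda_k\ \geq\ 4\pi^2\left(\frac{k}{\omega_d|\Omega|}\right)^{2/d},\qquad k=1,2,\dots
\end{align}

P\'olya [P2] proved \eqref{polya} for tiling domains. On an arbitrary domain it holds up to the factor $d/(d+2)$ by F. Berezin [Be] and by P. Li and S.-T. Yau [LY]. For recent improvements of this factor see [Sp] and [WX]. A. Laptev [La] showed that \eqref{polya} passes from a domain of dimension at least two to its products with other domains. Further classes built from products and partitions are given in [HW] and [FS].

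N. Filonov, M. Levitin, I. Polterovich and D. Sher proved the conjecture for balls in [FLPS1] and for planar annuli in [FLPS2], and Y. Li [Li] proved it for spherical shells. These are the results closest to ours. Q. Tang and Z. Wang [TW] have recently settled the case of all bounded simply connected planar domains.

The eigenvalues of balls and shells are given by zeros of Bessel functions and of their cross products. A general domain of revolution has no such description, since separation of variables leaves a partial differential equation on an arbitrary profile. Our approach does not require solving this equation.

Write $\R^d=\R^m\times\R^n$ with $m\geq2$, $n\geq0$ and coordinates $(x,y)$. We call $\Omega$ \emph{$m$-symmetric} if it is invariant under the group $O(m)$ acting on $x$. The \emph{sections} of such a set are
$$\Omega(r):=\{y\in\R^n\mid (x,y)\in\Omega\ \textup{for}\ |x|=r\},\qquad r>0.$$

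\begin{thm}\label{main}
Let $\Omega\subset\R^d$ be a non-empty open set of finite measure. P\'olya's inequality \eqref{polya} holds for all $k$ in each of the following cases.
\begin{enumerate}[\upshape(i)]
\item $d\geq4$ and $\Omega$ is $4$-symmetric.
\item $d\geq2$, $\Omega$ is $2$-symmetric, and there is $r_0\geq0$ such that $\Omega(r)=\emptyset$ for $0<r\le r_0$ and $\Omega(r)\supset\Omega(s)$ for $r_0<r<s$.
\item $d=3$, $\Omega$ is $2$-symmetric, and every non-empty section is an interval.
\end{enumerate}
\end{thm}

Case (i) contains every $m$-symmetric set with $m\geq4$. It therefore settles the conjecture for all domains of revolution about a line in dimension $d\geq5$. The profile may be any open set, with any number of holes.

Case (ii) with $r_0=0$ covers the \emph{complete Hartogs domains} in $\C\times\R^{d-2}$, those which contain $(\zeta z,y)$ whenever they contain $(z,y)$ and $|\zeta|\le1$. Examples are the $2$-symmetric convex bodies and the bounded complete Reinhardt domains in $\C^k$. Case (iii) contains the solid tori and every ring obtained by rotating a bounded convex profile. The known theorems on balls, on annuli and, for $d\geq4$, on shells are special cases.

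We do not prove the conjecture for general domains, and we do not treat the Neumann problem. The symmetric cases that remain are described in Section \ref{open}.

Our doubled operator resembles B. Vertman's construction in [V], where a complex with relative and a complex with absolute boundary conditions are joined by an anti-diagonal chirality operator. We use three ideas from the literature. The logarithmic substitution, and the link between four dimensions and the Lieb--Thirring inequality of order $3/2$, are due to V. Glaser, H. Grosse and A. Martin [GGM]. The use of matrix potentials for the remaining variables is due to A. Laptev and T. Weidl [LW]. Section \ref{determinant} adapts the trace formulas of [ZF] and [ZS].

\section{Motivation for the doubled construction}

On an $m$-symmetric domain the eigenvalue problem splits into a family of problems on the profile, indexed by $\nu=\ell+m/2-1$, where $\ell$ is the degree of a spherical harmonic. The family makes sense for all $\nu\geq0$. Sharp one-dimensional inequalities control an integral over $\nu$, while the counting function is a sum.

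The sum can exceed the integral. For $m=4$, a branch of eigenvalues which stays below the given level up to $\nu=\mu$ contributes $\sum_{\nu<\mu}\nu^2$ to the sum and $\mu^3/3$ to the integral. For Schr\"odinger operators this loss is real, and the sharp constant of [GGM] is three times the Weyl constant. To reach \eqref{polya} we have to gain half a step in $\nu$ from the Dirichlet condition, without knowing the shape of the boundary.

The gain comes from duality. In the variable $t=\log|x|$ the radial energy is that of the flat connection $\nabla=d-\nu\,dt$, and the Dirichlet condition is its relative boundary condition. As observed in [V], the Hodge star exchanges relative and absolute conditions, so it acts naturally on the sum of the two complexes. We consider a function $u$ together with $*\nabla u$. The second component has no prescribed boundary values. It still vanishes outside the domain, and this is all we retain about it.

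The $L^2$-norm of $u$ carries the weight $e^{2t}$, which is not parallel. Eliminating the first component therefore replaces $\nu$ by $\nu+1$. This is enough for $m=4$. For $m=2$ we keep both components. The determinant of the doubled operator is then bounded by one on the line $\re\nu=-1/2$, which gives exactly the half step.

\section{Definition of the comparison operator}\label{comparison}

Put
$$N(\Omega):=\#\{k\mid\lambda_k<1\},\qquad W(\Omega):=(2\pi)^{-d}\omega_d|\Omega|.$$
The three classes in Theorem \ref{main} are invariant under dilations, so it suffices to prove $N(\Omega)\le W(\Omega)$. Indeed, applied to $\sqrt\lambda\,\Omega$ with $\lambda>\lambda_k$ this gives $k\le W(\Omega)\lambda^{d/2}$, and \eqref{polya} follows as $\lambda\to\lambda_k$.

The \emph{index} of a quadratic form is the largest dimension of a subspace on which it is negative definite. By the min-max principle, $N(\Omega)$ is the index of $\|df\|^2-\|f\|^2$ on $C_0^\infty(\Omega)$. It does not change if we intersect $\Omega$ with $\{|x|<R,\ |y|<R\}$ for large $R$. This operation preserves each of the three classes and does not increase $W$. We assume from now on that $\Omega$ is bounded and $m$-symmetric, and that $N(\Omega)\geq1$.

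Define
$$G_t:=\Omega(e^t),\qquad M:=\{(t,y)\in\R\times\R^n\mid y\in G_t\}.$$
The set $M$ is open. We view functions on $M$ as functions of $t$ with values in $L^2(\R^n)$ and denote the $t$-derivative by a dot. We write $\chi_t$ for multiplication by the indicator function of $G_t$. Let
$$\kappa(\eta):=(1-|\eta|^2)_+^{1/2},\qquad c_j:=(2\pi)^{-n}\int_{\R^n}\kappa(\eta)^j\,d\eta,$$
and denote the Fourier multiplier with symbol $\kappa$ by the same letter. For $n=0$ we have $L^2(\R^0)=\C$, $\kappa=c_j=1$ and $|G_t|\in\{0,1\}$.

Since $\omega_d=\omega_m\int\kappa^m d\eta$ and $|\Omega|=m\omega_m\int e^{mt}|G_t|\,dt$, the Weyl term is
\begin{align}
W(\Omega)&=\frac{c_2}{2}\int_\R e^{2t}|G_t|\,dt\quad\textup{if}\ m=2,\label{weyl2}\\
W(\Omega)&=\frac{c_4}{16}\int_\R e^{4t}|G_t|\,dt\quad\textup{if}\ m=4.\label{weyl4}
\end{align}

For $\nu\geq0$ let $N_\nu$ be the index on $C_0^\infty(M)$ of the form
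$$Q_\nu(u):=\int_\R\Big(\|\dot u-\nu u\|^2-e^{2t}\big(\|u\|^2-\|d_yu\|^2\big)\Big)dt,$$
where the norms are those of $L^2(\R^n)$.

\begin{lemma}\label{separation}
We have
$$N(\Omega)=N_0+2\sum_{\nu=1}^\infty N_\nu\quad\textup{if}\ m=2,\qquad
N(\Omega)=\sum_{\nu=1}^\infty\nu^2N_\nu\quad\textup{if}\ m=4.$$
\end{lemma}

\begin{proof}
The axis $\{x=0\}$ has codimension at least two, so $C_0^\infty(\Omega\setminus\{x=0\})$ is dense in $H^1_0(\Omega)$. Fix an orthonormal basis of spherical harmonics on $S^{m-1}$. The projections onto the corresponding components preserve this dense space. They are mutually orthogonal for the $L^2$-product and for the Dirichlet form. Hence $N(\Omega)$ is the sum of the indices on the components.

Let $Y$ be a basis element of degree $\ell$ and put $q=m/2-1$. Its component consists of the functions
$$f=|x|^{-q}u(\log|x|,y)\,Y(x/|x|),\qquad u\in C_0^\infty(M).$$
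In polar coordinates
$$\|df\|^2-\|f\|^2=\int_\R\Big(\|\dot u-qu\|^2+\ell(\ell+2q)\|u\|^2-e^{2t}\big(\|u\|^2-\|d_yu\|^2\big)\Big)dt.$$
Since $\int\re\langle\dot u,u\rangle\,dt=0$, this equals $Q_{\ell+q}(u)$. On $S^1$ there is one harmonic of degree zero and there are two of each positive degree. On $S^3$ there are $(\ell+1)^2$ harmonics of degree $\ell$.
\end{proof}

We next bound the transversal part of $Q_\nu$.

\begin{lemma}\label{slice}
Let $G\subset\R^n$ be bounded and open, with indicator function $\chi$, and let $w\in C_0^\infty(G)$. Then
$$\|w\|^2-\|dw\|^2\le\|\kappa w\|^2.$$
If $n=1$ and $G$ is an interval, then even
$$\|w\|^2-\|dw\|^2\le\|\chi\kappa w\|^2.$$
\end{lemma}

\begin{proof}
The first inequality follows from Plancherel's theorem and $1-|\eta|^2\le\kappa^2$.

For the second, put $\sigma(\eta):=\operatorname{sgn}(\eta)(\eta^2-1)_+^{1/2}$. Let $s(\zeta)$ be the branch of $\sqrt{\zeta^2-1}$ on $\C\setminus[-1,1]$ with $s(\zeta)\sim\zeta$ at infinity. Its boundary values on $\R$ are $\sigma+i\kappa$ from above and $\sigma-i\kappa$ from below. Write $\widehat w(\zeta)=\int e^{-i\zeta y}w(y)\,dy$.

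Let $y\geq\sup G$. Three integrations by parts give $e^{i\zeta y}\widehat w(\zeta)=O(|\zeta|^{-3})$ uniformly in the closed upper half-plane. By Cauchy's theorem
$$\int_\R(\sigma+i\kappa)(\eta)\,e^{i\eta y}\,\widehat w(\eta)\,d\eta=0.$$
For $y\le\inf G$ the lower half-plane gives the same identity with $\sigma-i\kappa$. Hence $|\kappa w|=|\sigma w|$ at every point outside $G$, and $\|(1-\chi)\kappa w\|\le\|\sigma w\|$. Since $1-\eta^2=\kappa^2-\sigma^2$, we obtain
$$\|w\|^2-\|dw\|^2=\|\kappa w\|^2-\|\sigma w\|^2\le\|\chi\kappa w\|^2.$$
\end{proof}

We now introduce the doubled complex. Let $I=[a,b]$ be a compact interval and $E$ a finite-dimensional Hermitian vector space. Consider on $I\times E$ the flat connections $\nabla=d-\nu\,dt$ and $\nabla'=d+\nu\,dt$, which are dual to each other for real $\nu$. We give them the domains
$$\dom:=\{\phi\in H^1(I,E)\mid\phi(b)=0\},\qquad\dom':=\{\psi\in H^1(I,E)\mid\psi(a)=0\}.$$
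At each end of $I$, one complex carries the relative condition and the other the absolute one.

\begin{defn}
Put $(\widetilde\dom,\widetilde\nabla):=(\dom,\nabla)\oplus(\dom',\nabla')$. The chirality operator on one-forms and the odd-signature operator on functions are
$$\widetilde\Gamma:=\begin{pmatrix}0&-*\\ *&0\end{pmatrix},\qquad
\B_\nu:=\widetilde\Gamma\widetilde\nabla=\begin{pmatrix}0&-\partial_t-\nu\\ \partial_t-\nu&0\end{pmatrix}.$$
\end{defn}

This resembles [V, Section 3], except that the two ends are treated differently and the second summand carries the dual connection. For real $\nu$ the operators $-*\nabla:\dom\to L^2(I,E)$ and $*\nabla':\dom'\to L^2(I,E)$ are bijective. Their inverses are the mutually adjoint operators
$$(K_\nu h)(t)=\int_t^be^{\nu(t-s)}h(s)\,ds,\qquad(K_\nu^*h)(t)=\int_a^te^{-\nu(t-s)}h(s)\,ds.$$

\begin{defn}
A \emph{weight} is a bounded measurable function on $I$ whose values are non-negative Hermitian endomorphisms of $E$. The \emph{comparison operator} of two weights $\alpha,\beta$ is
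$$T_\nu:=\beta^{1/2}K_\nu^*\,e^{2t}\alpha\,K_\nu\,\beta^{1/2},\qquad\nu\geq0.$$
It is compact and non-negative on $L^2(I,E)$. We write $\NN(T_\nu)$ for the number of its eigenvalues greater than one, with multiplicity.
\end{defn}

The next result replaces the domain by a pair of weights that does not depend on $\nu$.

\begin{prop}\label{reduction}
There are $I$, $E$ and weights $\alpha,\beta$ such that
\begin{align}\label{compare}
N_\nu\le\NN(T_\nu)\quad\textup{for all}\ \nu=\ell+m/2-1,\quad\ell=0,1,2,\dots
\end{align}
and such that
\begin{align}\label{caseA}
\alpha=\one,\qquad\tr\beta(t)\le c_2|G_t|,\qquad\tr\beta(t)^2\le c_4|G_t|.
\end{align}
In case \textup{(ii)} of Theorem \ref{main} the weight $\beta$ is moreover non-increasing. In case \textup{(iii)} we may replace \eqref{caseA} by
\begin{align}\label{caseB}
\alpha=\beta,\qquad\tr\beta(t)^2\le c_2|G_t|.
\end{align}
\end{prop}

\begin{proof}
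To obtain \eqref{caseA} put $J:=\kappa$ and $L_t:=\one$. To obtain \eqref{caseB} put $J:=\kappa^{1/2}$ and $L_t:=\chi_t\kappa^{1/2}$.

Only finitely many of the numbers $N_\nu$ in \eqref{compare} are non-zero. For each of these choose a subspace $X_\nu\subset C_0^\infty(M)$ of dimension $N_\nu$ on which $Q_\nu$ is negative definite. Let $I=[a,b]$ be the smallest interval such that all these functions are supported in $I\times\R^n$. By Lemma \ref{slice},
$$\int_I\|\dot u-\nu u\|^2dt<\int_Ie^{2t}\|L_tJu\|^2dt,\qquad u\in X_\nu\setminus\{0\}.$$
Let $P$ run through a sequence of orthogonal projections of finite rank in $L^2(\R^n)$ which converges strongly to the identity. By dominated convergence, $\int_Ie^{2t}\|L_tPJu\|^2dt$ tends to the right hand side. There are finitely many spaces $X_\nu$, each of finite dimension. We can therefore fix $P$ such that
\begin{align}\label{strict}
\int_I\|\dot u-\nu u\|^2dt<\int_Ie^{2t}\|L_tPJu\|^2dt,\qquad u\in X_\nu\setminus\{0\},
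\end{align}
for all of them. Let $E$ be the range of $P$ and put
$$\alpha(t):=PL_t^*L_t|_E,\qquad\beta(t):=PJ\chi_tJ|_E.$$

The operator $C_t:=PJ\chi_t:L^2(\R^n)\to E$ satisfies $C_tC_t^*=\beta(t)$. Put $U_t:=\beta(t)^{-1/2}C_t$, where the inverse is taken on the range of $\beta(t)$ and is zero on its kernel. Then $U_t$ is measurable in $t$, $\|U_t\|\le1$ and $C_t=\beta(t)^{1/2}U_t$. For $u\in X_\nu$ define
$$\phi:=PJu\in\dom,\qquad h:=U_t(\dot u-\nu u)\in L^2(I,E).$$
The function $\dot u-\nu u$ vanishes outside $M$. Hence
$$\dot\phi-\nu\phi=PJ\chi_t(\dot u-\nu u)=\beta^{1/2}h,$$
that is, $\phi=-K_\nu\beta^{1/2}h$. For $u\neq0$ we infer from \eqref{strict} that
$$\langle T_\nu h,h\rangle=\int_Ie^{2t}\langle\alpha\phi,\phi\rangle\,dt>\int_I\|\dot u-\nu u\|^2dt\geq\|h\|^2.$$
In particular the linear map $u\mapsto h$ is injective. The min-max principle gives \eqref{compare}.

It remains to check the properties of the weights. Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. We have $\|\kappa^j\chi_t\|_2^2=c_{2j}|G_t|$ by Plancherel's theorem, and $\|SS^*\|_2=\|S^*S\|_2$ for any bounded $S$. For the first choice of $J$ and $L_t$ this gives
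$$\tr\beta\le\|\kappa\chi_t\|_2^2=c_2|G_t|,\qquad
\tr\beta^2\le\|\kappa\chi_t\kappa\|_2^2=\|\chi_t\kappa^2\chi_t\|_2^2\le c_4|G_t|.$$
For the second choice $\alpha=\beta$, and
$$\tr\beta^2\le\|\kappa^{1/2}\chi_t\kappa^{1/2}\|_2^2=\|\chi_t\kappa\chi_t\|_2^2\le c_2|G_t|.$$
Finally, $G_a\neq\emptyset$ by the choice of $I$. In case (ii) this forces $e^a>r_0$. Then $\chi_t$ is non-increasing on $I$, and so is $\beta$.
\end{proof}

\section{Duality shift and four-dimensional rotations}\label{four}

We need the following sharp Lieb--Thirring inequality, which is a special case of the main theorem of [LW].

\begin{thm}\label{LaptevWeidl} \textup{[A. Laptev, T. Weidl]}
Let $V$ be a bounded, measurable, compactly supported function on $\R$ with values in the non-negative Hermitian endomorphisms of $E$. Let $-\mu_j^2$, $\mu_j>0$, be the negative eigenvalues of $-\partial_t^2-V$ in $L^2(\R,E)$, with multiplicity. Then
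$$\sum_j\mu_j^3\le\frac3{16}\int_\R\tr V(t)^2\,dt.$$
\end{thm}

For $\alpha=\one$ the comparison operator is controlled by such a Schr\"odinger operator, taken at the shifted parameter $\nu+1$.

\begin{prop}\label{shift}
Let $\alpha=\one$. Put $V:=e^{2t}\beta$ on $I$ and $V:=0$ elsewhere, and let $\mu_j$ be as in Theorem \ref{LaptevWeidl}. Then for every $\nu\geq0$
$$\NN(T_\nu)\le\#\{j\mid\mu_j>\nu+1\}.$$
\end{prop}

\begin{proof}
Extend $h\in L^2(I,E)$ by zero and put
$$F(t):=\int_t^\infty e^{(\nu+1)(t-s)}V(s)^{1/2}h(s)\,ds,\qquad t\in\R.$$
On $I$ we have $F=e^tK_\nu\beta^{1/2}h$. Moreover $F\in H^1(\R,E)$ and $(\nu+1-\partial_t)F=V^{1/2}h$. By Plancherel's theorem
$$\langle T_\nu h,h\rangle=\int_I|F|^2dt\le\int_\R|F|^2dt=\big\langle V^{1/2}\big(-\partial_t^2+(\nu+1)^2\big)^{-1}V^{1/2}h,h\big\rangle.$$
By the Birman--Schwinger principle, the operator on the right has as many eigenvalues greater than one as $-\partial_t^2-V$ has eigenvalues less than $-(\nu+1)^2$.
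\end{proof}

For a ball this shift is a classical fact. The Dirichlet eigenvalues of degree $\ell$ are the depths at which the spherical square well acquires a bound state of degree $\ell+1$. Propositions \ref{reduction} and \ref{shift} retain one direction of this statement for every profile.

We can now prove case (i) of Theorem \ref{main}, in a slightly stronger form.

\begin{thm}\label{thm-four}
Let $\Omega$ be $4$-symmetric with $N(\Omega)\geq1$. Then
$$\big(3W(\Omega)\big)^{1/3}\geq\big(3N(\Omega)\big)^{1/3}+\frac12.$$
In particular \eqref{polya} holds with strict inequality on every $4$-symmetric open set of finite measure.
\end{thm}

\begin{proof}
Take $m=4$ and the weights \eqref{caseA}. Lemma \ref{separation} and Propositions \ref{reduction} and \ref{shift} give
$$N(\Omega)\le\sum_j\ \sum_{1\le\nu<\mu_j-1}\nu^2,$$
where $\nu$ runs through the integers. Only the $\mu_j>2$ contribute, and there is at least one of them. We discard the others and put $x_j:=\mu_j-1/2$. For every positive integer $L$,
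$$\sum_{\nu=1}^L\nu^2=\frac13\Big(L+\frac12\Big)(L^2+L)\le\frac13\Big(L+\frac12\Big)^3.$$
Hence $3N(\Omega)\le X^3$, where $X:=(\sum_jx_j^3)^{1/3}$. Since $\sum_jx_j^2\geq X^2$ and $\sum_jx_j\geq X$, expanding the cubes yields $\sum_j(x_j+1/2)^3\geq(X+1/2)^3$. By Theorem \ref{LaptevWeidl}, \eqref{caseA} and \eqref{weyl4},
$$\Big(X+\frac12\Big)^3\le\sum_j\mu_j^3\le\frac3{16}\int_Ie^{4t}\tr\beta^2\,dt\le\frac{3c_4}{16}\int_\R e^{4t}|G_t|\,dt=3W(\Omega).$$
This proves the first assertion. The dilation argument at the beginning of Section \ref{comparison} turns it into
$$3W(\Omega)\lambda_k^{d/2}\geq\big((3k)^{1/3}+1/2\big)^3>3k.$$
\end{proof}

\section{Determinant of the doubled operator and plane rotations}\label{determinant}

For $m=2$ the same argument would need a Lieb--Thirring inequality of order $1/2$ with the Weyl constant, which is false for general potentials. We work instead with the full operator $\B_\nu$. Given weights $\alpha,\beta$ and $\nu\in\C$, the equation $\B_\nu(\phi,\psi)=(e^{2t}\alpha\phi,\beta\psi)$ reads
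\begin{align}\label{system}
\dot\phi=\nu\phi+\beta\psi,\qquad\dot\psi=-\nu\psi-e^{2t}\alpha\phi.
\end{align}

\begin{defn}
Let $(\Phi_\nu,\Psi_\nu)$ be the $\operatorname{End}(E)$-valued solution of \eqref{system} with $\Phi_\nu(a)=\one$ and $\Psi_\nu(a)=0$. The \emph{determinant} of the doubled operator is the entire function
$$\rho(\nu):=\det\big(e^{-\nu(b-a)}\Phi_\nu(b)\big).$$
\end{defn}

It vanishes precisely when \eqref{system} has a non-zero solution in $\widetilde\dom$.

\begin{lemma}\label{asymptotics}
The function $\rho$ is bounded on $\{\re\nu\geq-1/2\}$. For real $\nu\to+\infty$,
$$\rho(\nu)=1-\frac1{2\nu}\int_Ie^{2t}\tr(\alpha\beta)\,dt+o(\nu^{-1}).$$
\end{lemma}

\begin{proof}
Put $Z(t):=e^{-\nu(t-a)}\Phi_\nu(t)$. Solving the second equation in \eqref{system} and inserting the result into the first gives
\begin{align}\label{volterra}
Z(t)=\one-\int_a^t\beta(s)\int_a^se^{-2\nu(s-\tau)}e^{2\tau}\alpha(\tau)Z(\tau)\,d\tau\,ds.
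\end{align}
For $\re\nu\geq-1/2$ we have $|e^{-2\nu(s-\tau)}|\le e^{b-a}$. Gronwall's inequality then bounds $Z$ uniformly in $t$ and $\nu$.

For real $\nu\to+\infty$, equation \eqref{volterra} now gives $Z=\one+O(\nu^{-1})$ uniformly on $I$. Replacing $Z$ by $\one$ on its right hand side therefore causes an error $O(\nu^{-2})$. The kernels $2\nu e^{-2\nu s}$, $s>0$, form an approximate identity, so
$$2\nu\int_a^se^{-2\nu(s-\tau)}e^{2\tau}\alpha(\tau)\,d\tau\ \longrightarrow\ e^{2s}\alpha(s)\quad\textup{in}\ L^1(I).$$
Hence $Z(b)=\one-(2\nu)^{-1}\int_Ie^{2s}\beta\alpha\,ds+o(\nu^{-1})$. Taking the determinant completes the proof.
\end{proof}

In particular $\rho$ has only finitely many positive zeros. We denote them by $\nu_j$, each repeated according to its order.

\begin{lemma}\label{zeros}
For every $\nu\geq0$ we have $\NN(T_\nu)\le\#\{j\mid\nu_j>\nu\}$.
\end{lemma}

\begin{proof}
Let $\mu>0$ and $T_\mu h=h$. Put
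$$\phi:=-K_\mu\beta^{1/2}h\in\dom,\qquad\psi:=-K_\mu^*e^{2t}\alpha\phi\in\dom'.$$
Then $\beta^{1/2}\psi=T_\mu h=h$, so $(\phi,\psi)$ solves \eqref{system} with parameter $\mu$. Since $\psi(a)=0$, this solution is determined by $\phi(a)$, and so is $h$. Since $\phi(b)=0$, the vector $\phi(a)$ lies in $\ker\Phi_\mu(b)$. Thus
\begin{align}\label{order}
\dim\ker(\one-T_\mu)\le\dim\ker\Phi_\mu(b)\le\operatorname{ord}_\mu\rho.
\end{align}
For the last inequality, compute the determinant in a basis that begins with a basis of $\ker\Phi_\mu(b)$. The corresponding columns vanish at $\mu$.

The family $T_\mu$ is continuous in norm, and $\|T_\mu\|\to0$ as $\mu\to\infty$ because $\|K_\mu\|\le1/\mu$. For $i\le\NN(T_\nu)$, the $i$-th largest eigenvalue of $T_\mu$ therefore takes the value one at some $\mu>\nu$. Consequently
$$\NN(T_\nu)\le\sum_{\mu>\nu}\dim\ker(\one-T_\mu),$$
and \eqref{order} gives the claim.
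\end{proof}

The following estimate supplies the half step.

\begin{prop}\label{sumrule}
Assume that $\gamma\alpha=\beta$ for some non-increasing weight $\gamma$. Then $|\rho|\le1$ on the line $\re\nu=-1/2$, and
$$\sum_j(2\nu_j+1)\le\frac12\int_Ie^{2t}\tr(\alpha\beta)\,dt.$$
\end{prop}

\begin{proof}
Let $\re\nu=-1/2$ and let $(\phi,\psi)$ be an $E$-valued solution of \eqref{system} with $\psi(a)=0$. The Lipschitz function $\xi:=e^{-t/2}\psi$ satisfies
$$\dot\xi=-(\nu+1/2)\xi-e^{3t/2}\alpha\phi.$$
Since $\nu+1/2$ is imaginary and $\gamma\alpha=\beta$, we find almost everywhere
$$\frac d{dt}\big(e^t|\phi|^2\big)=2e^t\re\langle\beta\psi,\phi\rangle=-2\re\langle\gamma\xi,\dot\xi\rangle.$$
If $\gamma$ is smooth, integration by parts and $\xi(a)=0$ give
$$\int_I2\re\langle\gamma\xi,\dot\xi\rangle\,dt=\langle\gamma(b)\xi(b),\xi(b)\rangle-\int_I\langle\dot\gamma\xi,\xi\rangle\,dt\geq0.$$
In general we extend $\gamma$ by its values at the endpoints and mollify. This yields smooth non-increasing weights which converge to $\gamma$ in $L^1(I)$, so the integral on the left is still non-negative. Hence $e^b|\phi(b)|^2\le e^a|\phi(a)|^2$. This says that $e^{-\nu(b-a)}\Phi_\nu(b)$ is a contraction, and $|\rho(\nu)|\le1$ follows.

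By Lemma \ref{asymptotics} the entire function
$$\rho(\nu)\prod_j\frac{\nu+\nu_j+1}{\nu-\nu_j}$$
is bounded on $\{\re\nu\geq-1/2\}$. Each factor of the product has modulus one on the boundary line. By the Phragm\'en--Lindel\"of principle the function is bounded by one on the whole half-plane. For large real $\nu$ this means
$$|\rho(\nu)|\le\prod_j\frac{\nu-\nu_j}{\nu+\nu_j+1}=1-\frac1\nu\sum_j(2\nu_j+1)+O(\nu^{-2}).$$
Comparing the coefficient of $1/\nu$ with Lemma \ref{asymptotics} proves the estimate.
\end{proof}

\begin{thm}\label{thm-two}
In cases \textup{(ii)} and \textup{(iii)} of Theorem \ref{main} we have $N(\Omega)\le W(\Omega)$.
\end{thm}

\begin{proof}
Take $m=2$. In case (ii) use the weights \eqref{caseA} and put $\gamma:=\beta$. In case (iii) use the weights \eqref{caseB} and put $\gamma:=\one$. In both cases $\gamma$ is non-increasing, $\gamma\alpha=\beta$ and $\tr(\alpha\beta)\le c_2|G_t|$.

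By Lemma \ref{separation}, Proposition \ref{reduction} and Lemma \ref{zeros},
$$N(\Omega)\le\sum_j\#\{\ell\in\mathbb Z\mid|\ell|<\nu_j\}\le\sum_j(2\nu_j+1).$$
Proposition \ref{sumrule} and \eqref{weyl2} bound the last sum by
$$\frac{c_2}2\int_\R e^{2t}|G_t|\,dt=W(\Omega).$$
\end{proof}

Theorems \ref{thm-four} and \ref{thm-two} together prove Theorem \ref{main}.

\section{Open Problems}\label{open}

\noindent\emph{Three-dimensional Rotations}

\medskip\noindent
For an arbitrary $3$-symmetric set, Propositions \ref{reduction} and \ref{shift} lead to the bound $N(\Omega)\le\sum_j(\mu_j-1/2)_+^2$. To continue as in Section \ref{four} one would need the one-dimensional Lieb--Thirring inequality of order one with the Weyl constant. That inequality is false, see [LT]. A proof of \eqref{polya} in this case would have to retain more of the Dirichlet condition than our comparison operator does. It would cover all domains of revolution in $\R^4$.

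\bigskip\noindent\emph{Arbitrary Profiles in $\R^3$}

\medskip\noindent
The contour argument in Lemma \ref{slice} requires each point outside a section to lie on one side of the whole section. Proposition \ref{sumrule} lets us drop this requirement only when the sections shrink. We do not know how to treat profiles which have neither property.

\bigskip\noindent\emph{Neumann Counterpart}

\medskip\noindent
For the Neumann problem P\'olya's conjecture asks for a lower bound on the counting function. The passage to the second component in Proposition \ref{reduction} uses that extension by zero commutes with $\nabla$, which is special to the relative boundary condition. We do not know whether the absolute condition gives a comparable shift in the opposite direction.

\section{References}

\begingroup
\setlength{\parindent}{0pt}
\setlength{\parskip}{2mm}

[Be] F. A. Berezin \emph{``Covariant and contravariant symbols of operators''}, Math. USSR Izv. 6, 1117--1151 (1972)

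[FLPS1] N. Filonov, M. Levitin, I. Polterovich, D. Sher \emph{``P\'olya's conjecture for Euclidean balls''}, Invent. Math. 234, 129--169 (2023)

[FLPS2] N. Filonov, M. Levitin, I. Polterovich, D. Sher \emph{``P\'olya's conjecture for Dirichlet eigenvalues of annuli''}, J. London Math. Soc. 113 (2026)

[FS] P. Freitas, I. Salavessa \emph{``Families of non-tiling domains satisfying P\'olya's conjecture''}, J. Math. Phys. 64 (2023)

[GGM] V. Glaser, H. Grosse, A. Martin \emph{``Bounds on the number of eigenvalues of the Schr\"odinger operator''}, Comm. Math. Phys. 59, 197--212 (1978)

[HW] X. He, Z. Wang \emph{``P\'olya's conjecture for thin products''}, to appear in Int. Math. Res. Not.

[La] A. Laptev \emph{``Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces''}, J. Funct. Anal. 151, 531--545 (1997)

[Li] Y. Li \emph{``P\'olya's conjecture for Dirichlet eigenvalues of spherical shells and Aharonov--Bohm annuli''}, preprint, arXiv:2610.27707 (2026)

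[LT] E. H. Lieb, W. Thirring \emph{``Inequalities for the moments of the eigenvalues of the Schr\"odinger Hamiltonian and their relation to Sobolev inequalities''}, Studies in Mathematical Physics, Princeton Univ. Press, 269--303 (1976)

[LW] A. Laptev, T. Weidl \emph{``Sharp Lieb--Thirring inequalities in high dimensions''}, Acta Math. 184, 87--111 (2000)

[LY] P. Li, S.-T. Yau \emph{``On the Schr\"odinger equation and the eigenvalue problem''}, Comm. Math. Phys. 88, 309--318 (1983)

[P1] G. P\'olya \emph{``Mathematics and Plausible Reasoning''}, Princeton Univ. Press (1954)

[P2] G. P\'olya \emph{``On the eigenvalues of vibrating membranes''}, Proc. London Math. Soc. (3) 11, 419--433 (1961)

[Sp] R. Speciel \emph{``Planar Dirichlet eigenvalue bounds from a trace identity''}, preprint, arXiv:2610.05636 (2026)

[TW] Q. Tang, Z. Wang \emph{``Strict Dirichlet P\'olya inequality for simply connected planar domains''}, preprint, arXiv:2610.13139 (2026)

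[V] B. Vertman \emph{``Refined analytic torsion on manifolds with boundary''}, Geom. Topol. 13, 1989--2027 (2009)

[WX] Y. Wang, H. Xie \emph{``Improved Berezin--Li--Yau bounds for Dirichlet eigenvalues via Fourier coupling and frequency concentration''}, preprint, arXiv:2611.01741 (2026)

[ZF] V. E. Zakharov, L. D. Faddeev \emph{``Korteweg--de Vries equation: a completely integrable Hamiltonian system''}, Funct. Anal. Appl. 5, 280--287 (1971)

[ZS] V. E. Zakharov, A. B. Shabat \emph{``Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media''}, Soviet Phys. JETP 34, 62--69 (1972)

\endgroup

\end{document}
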